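\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\renewcommand{\d}{{\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\hP}{\widehat{\mathscr M}}
\newcommand{\sH}{\mathscr H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cell}{\mathsf C}
\newcommand{\1}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

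\begin{document}

\title[A single favorite region for the GMC in the Wiener space]
{A single favorite region for the Gaussian multiplicative chaos in the Wiener space and the stochastic heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Brownian motion in $\R^d$ weighted by the exponential of a spatially smoothed space-time white noise. Br\"oker and Mukherjee proved that at low temperature the endpoint of this {\it Gaussian multiplicative chaos} (GMC) is asymptotically purely atomic in the Ces\`aro sense. Their theorem allows the mass to be divided among many distant islands. We prove that there is only {\it one} island, and that no time average is needed: in every dimension and in the whole low temperature phase, the endpoint distribution centered at its mode is tight, uniformly in time. This is the {\it favorite region conjecture} for the model. We also show that the overlap of two independent paths concentrates under the GMC at a positive value, and that the fluctuations of the logarithm of the total mass diverge. The proof combines a strict inequality for the fractional moment Lyapunov exponents with a small perturbation of the noise.
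\end{abstract}

\maketitle

\section{Introduction and the main results.}

\subsection{Motivation.}

A Gaussian multiplicative chaos is obtained by weighting a reference measure with the exponential of a Gaussian field. When the field is strong enough, the normalized measure freezes on the highest peaks of the field. For log-correlated fields in a Euclidean domain the frozen measure is well understood: it has infinitely many atoms, whose weights follow a Poisson--Dirichlet law (\cite{MRV16}). The present article determines the number of atoms for the endpoint of a GMC on the Wiener space.

Fix $d\geq1$, and let $\bP_x$ be the law on $\Omega=C([0,\infty);\R^d)$ of a Brownian motion $W$ started at $x$. Let $\dot B$ be a white noise on $\R_+\times\R^d$, with law $\P$ and expectation $\E$. Let $\phi\geq0$ be a smooth radial probability density supported in $B_{1/2}(0)$, and put $V=\phi\star\phi$. For a bounded interval $I$, define
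$$
\sH_I(W)=\int_I\int_{\R^d}\phi(W_t-y)\,\dot B(t,y)\,\d y\,\d t .
$$
For $\beta>0$, the total mass of the GMC, the renormalized GMC and its endpoint distribution are
$$
\mathscr Z_T=\bE_0\big[\e^{\beta\sH_{[0,T]}-\frac12\beta^2V(0)T}\big],\qquad
\hP_T(\d W)=\frac{\e^{\beta\sH_{[0,T]}(W)-\frac12\beta^2V(0)T}}{\mathscr Z_T}\,\bP_0(\d W),\qquad
\bQ_T=\hP_T\,W_T^{-1}.
$$
The measure $\hP_T$ is also called the Brownian directed polymer in a Gaussian environment. By superadditivity, the limit
\begin{equation}\label{eq-Lambda}
\Lambda(\beta)=-\lim_{T\to\infty}\frac1T\,\E[\log\mathscr Z_T]\ \geq0
\end{equation}
exists. The {\it low temperature phase} is the set of $\beta$ with $\Lambda(\beta)>0$. We refer to \cite{MSZ16,BM19} for the phase transition.

Let $U_{t,\eps}=\{x\colon\bQ_t[B_1(x)]>\eps|B_1(0)|\}$. The main theorem of Br\"oker and Mukherjee \cite{BM19} states that if $\Lambda(\beta)>0$ and $\eps_t\to0$, then
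\begin{equation}\label{eq-BM}
\lim_{T\to\infty}\frac1T\int_0^T\bQ_t[U_{t,\eps_t}]\,\d t=1\qquad\P\text{-a.s.}
\end{equation}
This property, {\it asymptotic pure atomicity}, was introduced by Vargas \cite{V07}, following the partial localization results of \cite{CH02,CSY03}. Bates and Chatterjee \cite{BC20a} had proved it for lattice polymers.

Statement \eqref{eq-BM} gives no information at a given large time, and it does not restrict the distances between the islands that form $U_{t,\eps_t}$. The {\it favorite region conjecture} (see \cite[Section 1.3]{BC20a}) predicts that the endpoint distribution lives in one region of stochastically bounded diameter. The strongest result we know of in general dimension is {\it geometric localization with positive density}: for every $\eps>0$, one ball of fixed radius carries mass $1-\eps$ for {\it some positive fraction} of the times. It was proved in \cite{BC20a,Ba18} on the lattice and in \cite{BS20} for random walks in $\R^d$. The conjecture itself has been verified for exactly solvable models in $d=1$, namely the stationary log-gamma polymer (\cite{CN16}) and the continuum polymer driven by unsmoothed white noise (\cite{DZ24}, see also \cite{DGL22}). We prove it for the GMC $\hP_T$ in all dimensions.

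\subsection{The results.}

For $t>0$ let $x_t$ be a measurably chosen maximizer of $x\mapsto\bQ_t[B_1(x)]$. A maximizer exists because $\bQ_t$ has a density.

\begin{theorem}[A single favorite region]\label{thm-main}
Let $d\geq1$ and $\Lambda(\beta)>0$. For every $\eps>0$ there is a deterministic $r<\infty$ such that
\begin{equation}\label{eq-main-1}
\inf_{T>0}\ \E\big[\bQ_T[B_r(x_T)]\big]\geq1-\eps
\end{equation}
and
\begin{equation}\label{eq-main-2}
\liminf_{T\to\infty}\frac1T\int_0^T\bQ_t[B_r(x_t)]\,\d t\geq1-\eps\qquad\P\text{-a.s.}
\end{equation}
\end{theorem}

In the terminology of \cite{BC20a}, \eqref{eq-main-2} is geometric localization with {\it full} density. The theorem contains \eqref{eq-BM} and strengthens it as follows.

\begin{cor}[Pure atomicity without averaging]\label{cor-APA}
Let $d\geq1$ and $\Lambda(\beta)>0$. If $\eps_t\to0$ and $r_t\to\infty$, however slowly, then
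$$
\bQ_t\big[U_{t,\eps_t}\cap B_{r_t}(x_t)\big]\longrightarrow1\qquad(t\to\infty)
$$
in $\P$-probability, and also $\P$-almost surely in the Ces\`aro sense.
\end{cor}

Our method also describes the whole path. For an interval $I$, the {\it overlap} of two paths is
$$
\cR_I=\cR_I(W,W')=\frac1{|I|}\int_IV(W_t-W'_t)\,\d t .
$$
We write $\la\cdot\ra$ for the average over independent samples $W,W'$ of $\hP_T$.

\begin{theorem}[Overlap and fluctuations]\label{thm-second}
Let $d\geq1$ and $\Lambda(\beta)>0$. Then
\begin{equation}\label{eq-overlap}
\lim_{T\to\infty}\E\big\la(\cR_{[0,T]}-\la\cR_{[0,T]}\ra)^2\big\ra=0,\qquad
\lim_{c\downarrow0}\,\limsup_{T\to\infty}\E\big\la\1\{\cR_{[0,T]}\leq c\}\big\ra=0 .
\end{equation}
Moreover, for every $r<\infty$,
\begin{equation}\label{eq-fluct}
\lim_{T\to\infty}\ \sup_{x\in\R}\ \P\big[|\log\mathscr Z_T-x|\leq r\big]=0 .
\end{equation}
In particular, $\Var(\log\mathscr Z_T)\to\infty$.
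\end{theorem}

It was shown in \cite{BC20b}, and in \cite{BM20} for the present model, that a typical path has positive overlap with one of {\it finitely many} distinguished paths, provided that $\Lambda'(\beta)$ exists and is positive. Whether one path suffices for directed polymers was left open in \cite{BC20b}. By \eqref{eq-overlap}, one path suffices here, and no assumption on $\Lambda'$ is needed. We are not aware of an earlier proof of \eqref{eq-fluct} for $d\geq3$.

\begin{remark}
The hypothesis $\Lambda(\beta)>0$ is necessary for \eqref{eq-main-1}. Indeed, It\^o's formula gives $-\E[\log\mathscr Z_T]=\frac{\beta^2}2\int_0^T\E\|\phi\star\bQ_t\|_2^2\,\d t$ (see \cite[Section 2.4]{BM19}), while $\|\phi\star\bQ_t\|_2^2\geq\bQ_t[B_r(x_t)]^2/|B_{r+1}(0)|$.
\end{remark}

\begin{remark}[The stochastic heat equation]
Let $u_\eps$ solve the It\^o equation
$$
\partial_tu_\eps=\tfrac12\Delta u_\eps+\beta\eps^{\frac{d-2}2}\,u_\eps\,\big(\eps^{-d}\phi(\cdot/\eps)\star\dot B\big),\qquad u_\eps(0,\cdot)=\delta_0 .
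$$
By the Feynman--Kac formula and scaling, $u_\eps(t,x)\,\d x/\int u_\eps(t,y)\,\d y$ has the same law as the image of $\bQ_{t/\eps^2}$ under $x\mapsto\eps x$. So if $\Lambda(\beta)>0$, then by \eqref{eq-main-1} the normalized solution at any fixed time consists of a single spike of width $O(\eps)$.
\end{remark}

\begin{remark}
The proof gives no explicit bound on the radius $r$ and no rate in \eqref{eq-fluct}. It shows that the centered endpoint distributions are tight. We do not prove that they converge in law.
\end{remark}

\subsection{Outline of the proof and relation to earlier techniques.}

\subsubsection{Outline of the proof.} There are three steps.

\noindent{\it Step 1:} We show that $\E[\mathscr Z_T^m]$ has a strictly larger exponential rate than $\e^{-m\Lambda T}$ for {\it every} $m\in(0,1]$ (Theorem \ref{thm-gamma}). Consequently, a stretch of noise of duration $O(\log A)$ can multiply the weight of the paths by a large factor $A$ with probability at least $A^{-m}$, where $m$ is as small as we like. This is false in the frozen phase on a tree, and it is here that the polynomial volume growth of $\R^d$ is essential.

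\noindent{\it Step 2:} We cut the noise at an arbitrary time $a$ and insert an independent stretch. If the mass of $W_a$ were spread over too many places, some of them would receive a factor from Step 1, and the free energy would increase by more than is possible. It follows that $\e^{o(L)}$ unit cubes carry all but $\e^{-L}$ of the mass (Proposition \ref{prop-few}).

\noindent{\it Step 3:} We resample a fraction of order $L/n$ of the noise in a long window $[a,a+n]$. This preserves the law of the GMC. If different positions at time $a$ led to macroscopically different futures, their log-weights would receive different Gaussian increments with variance of order $L$. Among only $\e^{o(L)}$ competitors, one future would then dominate. Hence one future dominates already before the resampling (Proposition \ref{prop-perturb}). This gives decay of correlations along the path. Two independent paths must therefore meet shortly before time $T$, so their endpoints are close.

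\subsubsection{Relation to earlier techniques.} The submultiplicative bound in Lemma \ref{lem-lower} is the fractional moment argument of Comets and Vargas \cite{CV06}. Step 1 is inspired by the work of Junk and Lacoin \cite{JL24} on the equivalence of strong and very strong disorder. They also use favorable stretches of logarithmic length which are too rare to occur in a box of polynomial size. Their argument takes place at the exponent $m=1$ and relies on size-biasing. We work at an unknown exponent below $1$ and use a stopping time instead.

Step 2 is a cavity computation in the spirit of \cite{BC20a,BM19}, except that the new noise is placed inside the time interval. We do not use the compactification of \cite{MV16} on which those papers are built. The perturbation in Step 3 goes back to the stochastic stability of Aizenman and Contucci \cite{AC98}. The Ornstein--Uhlenbeck flow on this time scale was applied to localization in \cite{BC20b} and then in \cite{BM20}. The new point is to combine it with the count from Step 2.

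\medskip
\noindent{\it Organization of the rest of the article:} Section \ref{sec-fractional} carries out Step 1, and Section \ref{sec-decay} carries out Steps 2 and 3. The main results are deduced in Section \ref{sec-final}. Appendix \ref{sec-appendix} contains two routine estimates.

\section{Fractional moments of the partition function.}\label{sec-fractional}

\subsection{Notation and Gaussian estimates.}

From now on $\beta$ is fixed and $\Lambda=\Lambda(\beta)>0$. Constants $C,c\in(0,\infty)$ may change from line to line, and depend only on $d,\beta,\phi$ unless we say otherwise. Put $\kappa=\beta^2V(0)$ and $p=\kappa/2-\Lambda$. We normalize the weights by their {\it quenched} growth rate. For a probability measure $\mu$ on $\R^d$, set
$$
\mathfrak e_I(W)=\e^{\beta\sH_I(W)-p|I|},\qquad Z^\mu_T=\bE_\mu[\mathfrak e_{[0,T]}],\qquad f_\mu(T)=\E[\log Z_T^\mu].
$$
We omit $\mu$ when $\mu=\delta_0$. Thus $Z_T=\e^{\Lambda T}\mathscr Z_T$ and $f(T)=o(T)$. Let $g_t$ be the heat kernel, and let $Z_{s,t}(x,y)$ be $g_{t-s}(y-x)$ times the average of $\mathfrak e_{[s,t]}$ over the Brownian bridge from $(s,x)$ to $(t,y)$. These kernels satisfy the Chapman--Kolmogorov equation. The noise up to time $t$ generates $\mathcal F_t$. Since $\E[\mathfrak e_I(W)]=\e^{\Lambda|I|}$, the reflection principle gives
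\begin{equation}\label{eq-escape}
\E\,\bE_x\Big[\mathfrak e_{[0,u]};\ \sup_{t\leq u}|W_t-x|_\infty\geq R\Big]\leq4d\,\e^{\Lambda u-R^2/(2u)} .
\end{equation}

Let $\mathfrak H=L^2(\R_+\times\R^d)$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of both $\mathfrak H$ and $L^2(\R^d)$. We use two standard facts. First, by Gaussian concentration, if $\nu$ is a deterministic finite nonzero measure on $\Omega$ and $F=\log\int\e^{\beta\sH_I}\d\nu$, then
\begin{equation}\label{eq-conc}
\E\big[\e^{m(F-\E F)}\big]\leq\e^{m^2\kappa|I|/2}\qquad(m\in\R).
\end{equation}
Second, let $\Phi,\Psi\colon\Omega\to\mathfrak H$ be bounded, and let $\la\cdot\ra$ denote the average under the probability measure proportional to $\e^{\dot B(\Phi(W))}\nu(\d W)$. If $(\nu,\Phi,\Psi)$ is independent of $\dot B$, Gaussian integration by parts gives
\begin{equation}\label{eq-ibp}
\E\la\dot B(\Psi)\ra=\E\big\la(\Psi,\Phi-\la\Phi\ra)\big\ra .
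\end{equation}

\begin{lemma}[Erasing the noise]\label{lem-erase}
Let $\nu$ be a probability measure on $\Omega$ and $\mathcal A\subset\Omega$ a Borel set, neither depending on the noise in $I\times\R^d$. Let $\E_I$ be the expectation over that part of the noise, and $G$ the probability measure proportional to $\e^{\beta\sH_I}\nu$. Then
$$
0\leq\E_I\log\int\e^{\beta\sH_I}\d\nu\leq\frac{\kappa|I|}2,\qquad
\E_I\,G(\mathcal A)\leq\e^{\kappa|I|}\nu(\mathcal A),\qquad
\E_I\int\e^{\pm\sH_I}\d G\leq\e^{C|I|}.
$$
\end{lemma}
\begin{proof}
The first claim is Jensen's inequality. For the others, use $(\int\e^{\beta\sH_I}\d\nu)^{-1}\leq\int\e^{-\beta\sH_I}\d\nu$ and Fubini's theorem. For fixed paths, $\beta\sH_I(W)-\beta\sH_I(W')$ has variance at most $2\kappa|I|$ because $V\geq0$, and $(\beta\pm1)\sH_I(W)-\beta\sH_I(W')$ has variance at most $C|I|$.
\end{proof}

\subsection{Partition functions between cells.}

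For $z\in\Z^d$ we call $\cell_z=z+[-\frac12,\frac12)^d$ a {\it cell}. Define
$$
K_{s,t}(z,z')=\int_{\cell_z}\int_{\cell_{z'}}Z_{s,t}(x,y)\,\d y\,\d x,\qquad K_t(z)=K_{0,t}(0,z),\qquad K_t=\sum_zK_t(z),
$$
with the convention $K_{t,t}(z,z')=\1\{z=z'\}$. To join these quantities across a unit time interval we use
$$
\eta_t(z)=\inf_{x,y\in\cell_z}Z_{t,t+1}(x,y),\qquad
\bar\eta_t(z,z')=\sup_{x\in\cell_z,\,y\in\cell_{z'}}Z_{t,t+1}(x,y),\qquad\eta=\eta_0(0).
$$
By Lemma \ref{lem-kernel}, $\E|\log\eta|<\infty$, and $\bar C_m:=1+\sum_z\E[\bar\eta_0(0,z)^m]<\infty$ for $m\in(0,1]$. The Chapman--Kolmogorov equation yields
\begin{equation}\label{eq-glue}
K_{s,u}(z,z'')\geq K_{s,t}(z,z')\,\eta_t(z')\,K_{t+1,u}(z',z'')\qquad(s<t\leq u-1),
\end{equation}
and, for $u,n\in\N$,
\begin{equation}\label{eq-chain}
K_{n(u+1)-1}\leq\sum\ \prod_{i=1}^nK_{(i-1)(u+1),\,i(u+1)-1}(z'_{i-1},z_i)\ \prod_{i=1}^{n-1}\bar\eta_{i(u+1)-1}(z_i,z_i').
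\end{equation}
Here $z_0'=0$, and the sum is over $z_1,z_1',\dots,z_{n-1},z'_{n-1},z_n\in\Z^d$. In both displays the factors depend on disjoint time intervals and are independent. By the symmetry of $\phi$, a special case of \eqref{eq-glue} is
\begin{equation}\label{eq-return}
K_{2u+1}(0)\geq K_u(z)\,\eta_u(z)\,K_{u+1,2u+1}(z,0),\qquad\text{where}\quad K_{u+1,2u+1}(z,0)\overset{(d)}=K_u(z).
\end{equation}

By Jensen's inequality, $\E[\log K_t]\geq f(t)=o(t)$. Therefore
\begin{equation}\label{eq-subexp}
\E[K_t^m]\geq\e^{-o(t)}\qquad\text{for every }m>0 .
\end{equation}
Define the fractional Lyapunov exponents
$$
\gamma(m)=\limsup_{t\to\infty,\ t\in\N}\ \frac1t\log\E[K_t^m],\qquad m\in[0,2].
$$
The function $\gamma$ is finite, convex and nonnegative, with $\gamma(0)=0$ and $\gamma(1)=\Lambda>0$. The goal of this section is the following theorem.

\begin{theorem}\label{thm-gamma}
$\gamma(m)>0$ for every $m\in(0,1]$.
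\end{theorem}

We prepare its proof with three lemmas.

\begin{lemma}\label{lem-lower}
For $m\in(0,1]$ there is $c_m>0$ such that for all $u\in\N$,
\begin{equation}\label{eq-lower}
\max_z\E[K_u(z)^m]\geq c_mu^{-d}\max\{1,\E[K_u^m]\}.
\end{equation}
Moreover, as $\ell\to\infty$ through odd integers,
\begin{equation}\label{eq-logK}
\E[\log K_\ell(0)]\geq-o(\ell)\qquad\text{and}\qquad\E\big[(\log K_\ell(0))^2\big]\leq C\ell^2 .
\end{equation}
\end{lemma}
\begin{proof}
Let $\sigma=\sum_z\E[K_u(z)^m]$. Since $x\mapsto x^m$ is subadditive, $\sigma\geq\E[K_u^m]$, and \eqref{eq-chain} gives $\E[K^m_{n(u+1)-1}]\leq(\bar C_m\sigma)^n$. Letting $n\to\infty$ and using \eqref{eq-subexp}, we get $\sigma\geq1/\bar C_m$. By \eqref{eq-escape} and Jensen's inequality, there is $C_m$ such that the terms with $|z|_\infty>C_mu$ contribute at most $1/(2\bar C_m)\leq\sigma/2$ to $\sigma$. This proves \eqref{eq-lower}.

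By \eqref{eq-conc} and \eqref{eq-lower}, $\max_z\E[\log K_u(z)]\geq m^{-1}\log(c_mu^{-d})-m\kappa u/2$. Since $m$ is arbitrary, this maximum is at least $-o(u)$. Now \eqref{eq-return} gives the first part of \eqref{eq-logK}. The second part follows from the first, the bound $\E[\log K_\ell(0)]\leq\Lambda\ell$, and \eqref{eq-conc}.
\end{proof}

Let $Y^\ell_t(z)\leq K_{t,t+\ell}(z,z)$ be the contribution to $K_{t,t+\ell}(z,z)$ of the paths that satisfy $|W_s-z|_\infty\leq\ell^2$ for all $s\in[t,t+\ell]$. It depends only on the noise in $[t,t+\ell]\times\{|y-z|_\infty\leq\ell^2+\frac12\}$. Hence, for $\ell\geq2$, these variables are independent for sites at mutual $|\cdot|_\infty$-distance at least $3\ell^2$. Write $Y^\ell=Y^\ell_0(0)$.

\begin{lemma}[Favorable stretches]\label{lem-stretch}
Let $m'\in(0,1]$ satisfy $\gamma(m')>0$, and let $m>m'$. There is $c_*>0$ such that for infinitely many odd $\ell$ one can find $A$ with
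\begin{equation}\label{eq-stretch}
A\geq\e^{c_*\ell}\qquad\text{and}\qquad\P[Y^\ell\geq A]\geq A^{-m}.
\end{equation}
\end{lemma}
\begin{proof}
Take $c_*=\gamma(m')/3$ and $\ell=2u+1$. By \eqref{eq-return} and \eqref{eq-lower},
$$
\E[K_\ell(0)^{m'}]\geq\E[\eta^{m'}]\,\big(c_{m'}u^{-d}\,\E[K_u^{m'}]\big)^2\geq\e^{2c_*\ell}
$$
for infinitely many $u$. By \eqref{eq-escape}, $\E[K_\ell(0)-Y^\ell]\leq1$ for large $\ell$, so $\E[(Y^\ell)^{m'}]\geq\e^{2c_*\ell}-1$. If no $A$ satisfied \eqref{eq-stretch}, integrating the tail would give $\E[(Y^\ell)^{m'}]\leq\e^{c_*\ell}+m'/(m-m')$. This is impossible for large $\ell$.
\end{proof}

\begin{lemma}[Stopping]\label{lem-stop}
Suppose that $\theta\in(0,1]$ and $\gamma(\theta)=0$. Let $\tau$ be a bounded $\N$-valued stopping time for $(\mathcal F_t)$, and let $\xi\in\Z^d$ be $\mathcal F_\tau$-measurable. Then $\E[K_\tau(\xi)^\theta]\leq1/\E[\eta^\theta]$.
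\end{lemma}
\begin{proof}
The variable $\Pi=K_\tau(\xi)\eta_\tau(\xi)$ satisfies $\E[\Pi^\theta]=\E[K_\tau(\xi)^\theta]\,\E[\eta^\theta]$. The noise shifted by $(\tau+1,\xi)$ is a white noise independent of $\mathcal F_{\tau+1}$. Apply the same rule $(\tau,\xi)$ to the shifted noise, and iterate. After $k$ rounds we reach a time $\sigma_k\leq k(\|\tau\|_\infty+1)$. By \eqref{eq-glue}, $K_{\sigma_k}$ is at least a product of $k$ independent copies of $\Pi$. Hence
$$
\E[\Pi^\theta]^k\leq\sum_{t\leq k(\|\tau\|_\infty+1)}\E[K_t^\theta]\leq\e^{o(k)},
$$
and so $\E[\Pi^\theta]\leq1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-gamma}.}

Suppose that the theorem is false. By convexity and continuity, the zero set of $\gamma$ in $[0,1]$ is then an interval $[0,\theta]$ with $0<\theta<1$. We will contradict Lemma \ref{lem-stop} by waiting for a favorable stretch. In this proof constants may also depend on $\theta$.

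\medskip
\noindent{\bf Step 1: Marked sites.} Lemma \ref{lem-stop} gives $\E[K_u(z)^\theta]\leq C$ for all $u$ and $z$. We sum this over $|z|_\infty\leq Cu$ and use \eqref{eq-escape} for the other $z$. Together with \eqref{eq-lower}, this gives
\begin{equation}\label{eq-poly}
\E[K_u^\theta]\leq Cu^d\qquad\text{and}\qquad\E[K_u^{\theta/2}]\geq cu^{-d}\qquad(u\in\N).
\end{equation}
Put $\delta=\theta/(16d)$. Since $\gamma>0$ on $(\theta,1]$, Lemma \ref{lem-stretch} applies with $m=\theta+\delta/2$. Take a pair $(\ell,A)$ from that lemma and set
$$
n=\lfloor A^\delta\rfloor,\qquad q=\P[Y^\ell\geq A],\qquad t_k=k(\ell+1),\qquad D=\{z\in\Z^d\colon|z|_\infty\leq n^4\}.
$$
All estimates below hold for sufficiently large $\ell$. In particular $\ell+1\leq n$. By \eqref{eq-stretch} and Markov's inequality,
\begin{equation}\label{eq-q}
A^{-\theta-\delta/2}\leq q\leq CA^{-\theta}\leq Cn^{-16d}.
\end{equation}
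For $k\geq0$, call a site $z$ {\it $k$-marked} if $Y^\ell_{t_k}(z)\geq A$. For $k\geq1$, let $\mathcal N_k\in\mathcal F_{t_k-1}$ be the event that $D$ contains no $i$-marked site for any $i<k$.

\medskip
\noindent{\bf Step 2: Waiting has bounded cost.} We claim that
\begin{equation}\label{eq-wait}
\sum_{z\in D}\E\big[K_{t_k-1}(z)^\theta;\,\mathcal N_k\big]\geq\frac1{4\bar C_\theta}\qquad\text{for all }1\leq k\leq n .
\end{equation}
Let $b_k$ be the same sum taken over all of $\Z^d$, and let $v=nt_k-1\leq n^3$. Let $\mathcal N^*$ be the event that no site with $|z|_\infty\leq2n^4$ is $i$-marked for any $i<n^2$. By \eqref{eq-q}, its complement has probability at most $n^2(4n^4+1)^dq\leq Cn^{-10d}$. By \eqref{eq-poly} and the Cauchy--Schwarz inequality,
$$
\E[K_v^{\theta/2};\,\mathcal N^*]\geq cn^{-3d}-\big(Cn^{3d}\,n^{-10d}\big)^{1/2}\geq\tfrac c2\,n^{-3d}.
$$
Hence $\E[K_v^\theta;\,\mathcal N^*]\geq cn^{-6d}$.

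For an upper bound, decompose $K_v$ as in \eqref{eq-chain} with $u=t_k-1$. By \eqref{eq-escape}, the paths for which some $z_i'$ lies outside $D$ have expected total weight at most $4d\,\e^{\Lambda n^3-n^5/2}\leq\e^{-n^4}$. For the other paths we use the products in \eqref{eq-chain}. If $z'_{i-1}\in D$, then $\mathcal N^*$ implies the event $\mathcal N_k$ shifted by $((i-1)t_k,z'_{i-1})$. This shifted event depends on the same time interval as the $i$-th factor $K$, and we attach its indicator to that factor. Subadditivity of $x\mapsto x^\theta$ and independence now give
$$
cn^{-6d}\leq\E[K_v^\theta;\,\mathcal N^*]\leq(\bar C_\theta b_k)^n+\e^{-\theta n^4}.
$$
Taking $n$-th roots shows that $b_k\geq1/(2\bar C_\theta)$. Since $t_k\leq n^2$, \eqref{eq-escape} shows that the sites outside $D$ contribute $o(1)$ to $b_k$, uniformly in $k\leq n$. This proves \eqref{eq-wait}.

\medskip
\noindent{\bf Step 3: Stopping at the first mark.} Let $k_*$ be the smallest $k\in\{0,\dots,n\}$ for which $D$ contains a $k$-marked site, with $k_*=n$ if there is none. Then $\tau=t_{k_*}+\ell$ is a bounded stopping time. Let $\xi$ maximize $K_\tau(\cdot)$ over $D$. By \eqref{eq-glue},
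$$
K_\tau(\xi)^\theta\geq A^\theta\sum_{k=1}^n\max_{z\in D}\big(w_k(z)\1\{z\text{ is $k$-marked}\}\big),\qquad
w_k(z)=\1_{\mathcal N_k}\big(K_{t_k-1}(z)\,\eta_{t_k-1}(z)\big)^\theta,
$$
because only the term $k=k_*$ can be nonzero.

The $k$-marks are independent of $w_k$, which is $\mathcal F_{t_k}$-measurable. Split $D$ into its $(3\ell^2)^d$ residue classes modulo $3\ell^2$. Within one class the $k$-marks are independent, and $q|D|\leq1/2$ by \eqref{eq-q}. So a given site is the only $k$-marked site of its class with probability at least $q/2$. Bounding the maximum over $D$ from below by the average of the maxima over the classes, we obtain
$$
\E\Big[\max_{z\in D}w_k(z)\1\{z\text{ is $k$-marked}\}\Big]\geq\frac q{2(3\ell^2)^d}\sum_{z\in D}\E[w_k(z)]\geq c\,q\,\ell^{-2d},
$$
where the last inequality uses \eqref{eq-wait}. By \eqref{eq-q},
$$
\E[K_\tau(\xi)^\theta]\geq c\,nA^\theta q\,\ell^{-2d}\geq c\,A^{\delta/2}\ell^{-2d}.
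$$
Since $A\geq\e^{c_*\ell}$, the right side is unbounded as $\ell\to\infty$. This contradicts Lemma \ref{lem-stop}. \qed

\section{Decay of correlations along the path.}\label{sec-decay}

\subsection{Admissible sequences.}

To treat \eqref{eq-main-1} and \eqref{eq-main-2} together, we allow the initial distribution $\mu$ to be random and independent of the noise. Then $\P$, $\E$ and $f_\mu$ include the average over $\mu$. Given $(\mu,T)$, put
$$
G(\d W)=(Z_T^\mu)^{-1}\,\mathfrak e_{[0,T]}(W)\,\bP_\mu(\d W),\qquad\bQ_T^\mu=G\,W_T^{-1},
$$
and let $\la\cdot\ra$ denote the average over independent samples of $G$. Since the weight factorizes over time intervals, $W$ is a Markov process under $G$. For $a>0$, the law of $W_a$ under $G$ has a positive density.

We call a sequence $(\mu_j,T_j)$ {\it admissible} if $T_j\to\infty$ and
\begin{equation}\label{eq-adm}
\limsup_{j\to\infty}\big[f_{\mu_j}(T_j+\ell)-f_{\mu_j}(T_j)\big]\leq0\qquad\text{for every }\ell\in\N .
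\end{equation}
Along such a sequence, $G$ and $\la\cdot\ra$ refer to $(\mu_j,T_j)$.

\begin{lemma}\label{lem-adm}
If $T_j\to\infty$, then $(\delta_0,T_j)$ is admissible.
\end{lemma}
\begin{proof}
Fix $T$. For $\psi\in C_c^\infty(\R^d)$, let $\sH^\psi$ be the field $\sH_{[0,T]}$ with $\phi$ replaced by $\psi$, and let $\mathscr F(\psi)=\E\log\bE_0[\e^{\beta\sH^\psi}]$. By H\"older's inequality, $\mathscr F$ is convex. By Jensen's inequality and \eqref{eq-ibp},
$$
\mathscr F(\psi)-\mathscr F(\phi)\geq\beta\,\E\la\sH^{\psi-\phi}\ra\geq-2\beta^2T\|\phi\|\,\|\psi-\phi\| .
$$
Let $\psi_\lambda(x)=\lambda^{1/2+d/4}\phi(\sqrt\lambda\,x)$, so that $\psi_\lambda\star\psi_\lambda=\lambda V(\sqrt\lambda\,\cdot)$. Brownian scaling gives $\mathscr F(\psi_\lambda)=f(\lambda T)+p\lambda T$. The map $\lambda\mapsto\psi_\lambda\in L^2(\R^d)$ is twice continuously differentiable. So for $0\leq u\leq T/2$, the midpoint of $\psi_{1-u/T}$ and $\psi_{1+u/T}$ is within $Cu^2/T^2$ of $\phi$. Convexity and the last display give
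$$
f(T+u)+f(T-u)-2f(T)\geq-Cu^2/T\qquad(0\leq u\leq T/2).
$$
Apply this with $u=\ell$ at the points $T+\ell,\dots,T+(k-1)\ell$. For $T\geq\ell$ and $k\in\N$ we get
$$
f(T+\ell)-f(T)\leq\frac{f(T+k\ell)-f(T)}k+\frac{Ck\ell^2}T .
$$
Choose $k=\lceil\eps T\rceil$. Since $f(T)=o(T)$, the right side has limit superior at most $C\eps\ell^2$ as $T\to\infty$. Finally let $\eps\downarrow0$.
\end{proof}

Write $\phi_t=\phi(W_t-\cdot)\in L^2(\R^d)$. For an interval $I\subset[0,T]$, define $h_I=h_I(W)\in\mathfrak H$ by $h_I(t,y)=|I|^{-1/2}\1_I(t)\phi_t(y)$. Then
$$
\|h_I\|^2=V(0),\qquad\sH_I=|I|^{1/2}\dot B(h_I),\qquad\cR_I=(h_I(W),h_I(W')).
$$
We measure correlations by the operator norm of the covariance of $h_I$ under $G$, that is,
$$
\iota_I=\sup_{e\in\mathfrak H,\ \|e\|=1}\Var_G\big[(h_I,e)\big].
$$
The rest of this section proves the following theorem.

\begin{theorem}\label{thm-decay}
For every admissible sequence,
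$$
\lim_{N\to\infty}\ \limsup_{j\to\infty}\ \sup_{J}\ \E[\iota_J]=0,
$$
where the supremum is over the intervals $J\subset[0,T_j]$ with $|J|\geq N$.
\end{theorem}

The proof rests on two propositions, in which the admissible sequence is fixed.

\begin{prop}[Few cells carry the mass]\label{prop-few}
For every $\delta\in(0,1)$ there are arbitrarily large $L$ with the following property. For all large $j$ and all $a\in[1,T_j-1]$, there is a random union $S$ of at most $\e^{\delta L}$ cells, determined by $\mu_j$ and the noise, such that
$$
\P\big[G(W_a\notin S)>\e^{-L}\big]\leq\delta .
$$
\end{prop}

For a window $I=[a,a+n]\subset[0,T]$ with $a,n\geq1$, write $h=h_I$ and set
$$
\bar h(x)=\la h\,|\,W_a=x\ra,\qquad\iota(x)=\sup_{\|e\|=1}\Var_G\big[(h,e)\,\big|\,W_a=x\big],
$$
$$
\mathscr B(a,n)=\E\big\la\|\bar h(W_a)-\la h\ra\|^2\big\ra,\qquad\mathscr I(a,n)=\E\la\iota(W_a)\ra .
$$
The functions $\bar h$ and $\iota$ are defined for Lebesgue almost every $x$. The quantity $\mathscr B$ measures how much the path in $I$ remembers $W_a$, and $\mathscr I$ measures the correlations that remain once $W_a$ is given.

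\begin{prop}[Loss of memory]\label{prop-perturb}
For every $\delta\in(0,1)$ there are $C_\delta,n_\delta<\infty$, possibly depending on the sequence, such that for all large $j$, all $n\geq n_\delta$ and all $a\in[1,T_j-n]$,
$$
\mathscr B(a,n)\leq C\sqrt\delta+C_\delta\,\mathscr I(a,n)^{1/4}.
$$
\end{prop}

We prove the two propositions first and then deduce Theorem \ref{thm-decay}.

\subsection{Inserting noise: proof of Proposition \ref{prop-few}.}

Put $m=\delta/9$. By Theorem \ref{thm-gamma} and Lemma \ref{lem-stretch}, there are pairs $(\ell,A)$ satisfying \eqref{eq-stretch} with $\ell$ odd and arbitrarily large. For such a pair let
$$
L=\tfrac14\log A\geq\tfrac14c_*\ell,\qquad M=\lceil A^{2m}\rceil,\qquad q=\P[Y^\ell\geq A]\geq A^{-m}.
$$
For large $\ell$ we have $M\leq\e^{\delta L}$. We write $(\mu,T)$ for $(\mu_j,T_j)$.

\medskip
\noindent{\bf Step 1: The insertion inequality.} Let $\alpha(x)=\int\mu(\d x')Z_{0,a-1/2}(x',x)$ and $v(y)=\int Z_{a+1/2,T}(y,y')\,\d y'$. Define
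$$
Z^\circ=\int(\alpha\star g_{1/2})(v\star g_{1/2})\,\d x,\qquad
\pi(z)=\frac1{Z^\circ}\int_{\cell_z}(\alpha\star g_{1/2})(v\star g_{1/2})\,\d x .
$$
Thus $\pi$ is the law of the cell of $W_a$ after the noise in $[a-\frac12,a+\frac12]$ has been erased. Lemma \ref{lem-erase} gives $f_\mu(T)\leq\E[\log Z^\circ]+C$.

Next consider the system of length $T+\ell+1$. Erase the noise in $[a-\frac12,a+\frac12]$ and in $[a+\ell+\frac12,a+\ell+\frac32]$. The three remaining time intervals carry independent noises, and the last one has length $T-a-\frac12$. By Lemma \ref{lem-erase} and stationarity,
$$
f_\mu(T+\ell+1)\geq\E\log\iint(\alpha\star g_1)(x)\,\widetilde Z_{0,\ell}(x,y)\,(v\star g_1)(y)\,\d x\,\d y-C,
$$
where a tilde refers to a noise independent of $(\alpha,v)$. If $x$ and $w$ lie in the same cell, then $|x-x'|^2/2\leq|w-x'|^2+d$, so $g_1(x-x')\geq c\,g_{1/2}(w-x')$ for all $x'$. Restrict the double integral to $x,y$ in a common cell, apply this bound to both convolutions, and average over $w$ in that cell. The double integral is then at least $c^2Z^\circ\Sigma$, where $\Sigma=\sum_z\pi(z)\widetilde K_{0,\ell}(z,z)$. Hence
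\begin{equation}\label{eq-insert}
\E[\log\Sigma]\leq f_\mu(T+\ell+1)-f_\mu(T)+C .
\end{equation}

\medskip
\noindent{\bf Step 2: A spread-out $\pi$ gains too much.} Let $S$ be the union of the $M$ cells with the largest values of $\pi$, with ties broken by a fixed ordering of $\Z^d$. Let $\mathcal E$ be the event that the other cells have total $\pi$-mass greater than $\e^{-2L}$. By concavity,
\begin{equation}\label{eq-Sigma}
\log\Sigma\geq\sum_z\pi(z)\log\widetilde K_{0,\ell}(z,z).
\end{equation}
By \eqref{eq-logK}, conditionally on $\pi$ the right side has mean at least $-o(\ell)$ and $L^2$-norm at most $C\ell$.

On $\mathcal E$, the function $\min\{\pi,\e^{-2L}/M\}$ has total mass at least $\e^{-2L}$. Indeed, either all $M$ largest values of $\pi$ are at least $\e^{-2L}/M$, or the truncation does not affect the other values. Normalizing this function gives a probability vector $\hat\pi$ with $\hat\pi\leq1/M$ and $\pi\geq\e^{-2L}\hat\pi$. Conditionally on $\pi$, the variable
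$$
\Upsilon=\sum_z\hat\pi(z)\1\{\widetilde Y_0^\ell(z)\geq A\}
$$
has mean $q$. By the finite range of dependence, its variance is at most $(6\ell^2)^dq/M$. So $\Upsilon\geq q/2$ except with conditional probability at most $\eps_\ell=4(6\ell^2)^dA^{-m}$, and $\eps_\ell\to0$ as $\ell\to\infty$. When $\Upsilon\geq q/2$ and $\ell$ is large,
$$
\Sigma\geq\e^{-2L}Aq/2\geq A^{1/2-m}/2\geq\e^L .
$$
On the exceptional event we use \eqref{eq-Sigma} and the Cauchy--Schwarz inequality. This shows that on $\mathcal E$, for large $\ell$,
$$
\E[\log\Sigma\,|\,\pi]\geq(1-\eps_\ell)L-C\ell\sqrt{\eps_\ell}\geq L/2 .
$$
Off $\mathcal E$ the conditional expectation is at least $-o(\ell)$. Therefore \eqref{eq-insert} gives
$$
\tfrac12L\,\P[\mathcal E]\leq o(\ell)+C+f_\mu(T+\ell+1)-f_\mu(T),
$$
where the term $o(\ell)$ does not depend on $\mu$, $T$ or $a$. We first fix a large $\ell$ and then use \eqref{eq-adm}. Since $L\geq c_*\ell/4$, we obtain $\P[\mathcal E]\leq\delta/2$ for all large $j$, uniformly in $a$.

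Finally, $S$ and $\mathcal E$ do not depend on the noise in $[a-\frac12,a+\frac12]$. By Lemma \ref{lem-erase}, $\E[G(W_a\notin S);\,\mathcal E^{\rm c}]\leq\e^{\kappa-2L}$. Markov's inequality gives $\P[G(W_a\notin S)>\e^{-L}]\leq\delta/2+\e^{\kappa-L}\leq\delta$. \qed

\subsection{Perturbing the noise: proof of Proposition \ref{prop-perturb}.}

We need to know that a small displacement of $W_a$ has little effect.

\begin{lemma}\label{lem-shift}
Let $a,n\geq1$, $a+n\leq T$ and $\zeta\in\R^d$. For every random function $F\colon\R^d\to[-1,1]$, which may depend on the noise,
$$
\big|\E\la F(W_a+\zeta)-F(W_a)\ra\big|\leq C|\zeta|.
$$
Moreover, $\E\big\la\|\bar h(W_a+\zeta)-\bar h(W_a)\|\big\ra\leq C|\zeta|$.
\end{lemma}
\begin{proof}
Let $\mathsf k_t=\zeta(1-|t-a|)_+$, and let $G^\pm$ be the law of $W\pm\mathsf k$ under $G$. By the Cameron--Martin formula,
$$
\log\frac{\d G}{\d G^\pm}(W)=\beta\sH_{[0,T]}(W)-\beta\sH_{[0,T]}(W\mp\mathsf k)\mp\int\dot{\mathsf k}\cdot\d W+|\zeta|^2 .
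$$
So the two relative entropies of $G$ with respect to $G^\pm$ add up to $\beta\la\dot B(\Psi)\ra+2|\zeta|^2$, where
$$
\Psi(t,y)=2\phi(W_t-y)-\phi(W_t+\mathsf k_t-y)-\phi(W_t-\mathsf k_t-y).
$$
This function vanishes for $|t-a|\geq1$, and $\|\Psi\|\leq C|\zeta|^2$. By \eqref{eq-ibp}, the expected sum of the entropies is at most $C|\zeta|^2$. Pinsker's inequality gives $\E\|G-G^+\|_{\rm TV}\leq C|\zeta|$, which proves the first claim.

For the second, let $e(x)$ be the unit vector in the direction of $\bar h(x)-\bar h(x-\zeta)$, or $0$ if this difference vanishes. The bounded function $\Xi(W)=(e(W_a),\bar h(W_a)-h(W))$ has mean zero under $G$. Since $\|h(W+\mathsf k)-h(W)\|\leq C|\zeta|$, its mean under $G^+$ is at least $\la\|\bar h(W_a+\zeta)-\bar h(W_a)\|\ra-C|\zeta|$. The total variation bound completes the proof.
\end{proof}

We now prove Proposition \ref{prop-perturb}.

\medskip
\noindent{\bf Step 1: The perturbed measure.} Let $s>0$ and $n\geq\max\{1,s,4\beta s\}$. Let $\dot B'$ be an independent copy of the noise. Define
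$$
\dot B^*=\sqrt{1-s/n}\;\dot B+\sqrt{s/n}\;\dot B'\quad\text{on }I\times\R^d,\qquad\dot B^*=\dot B\quad\text{elsewhere}.
$$
This is again a white noise. We mark the objects built from $(\mu,\dot B^*)$ with a star, so they have the same law as the unstarred ones. We have $\d G^*=\e^X\d G/\la\e^X\ra$, where
$$
X=\beta\sqrt s\,\dot B'(h)-\beta\lambda\,\sH_I/n,\qquad\lambda=n\big(1-\sqrt{1-s/n}\big)\in[0,s].
$$
By Lemma \ref{lem-erase} and Jensen's inequality, $\E\la\e^{u\sH_I/n}\ra\leq\e^{C|u|}$ for $|u|\leq n$. Integrating first over $\dot B'$, we find a constant $C_1=C_1(d,\beta,\phi)$ such that $\E\la\e^{\pm4X}\ra\leq\e^{C_1s}$.

Take $L$ and $S$ from Proposition \ref{prop-few}, with $L$ so large that $\e^{-L/4}\leq\delta$ and $1+(3/\delta)^d\e^{\delta L}\leq\e^{2\delta L}$. Choose
$$
s=L/(2C_1),\qquad n_\delta=\max\{1,s,4\beta s\}.
$$
Then $\E\la\e^{\pm4X}\ra\leq\e^{L/2}$. For any $F\geq0$, which may depend on the path and on both noises, we have $\la F\ra^*\leq\la F^2\ra^{1/2}\la\e^{2X}\ra^{1/2}\la\e^{-X}\ra$. H\"older's and Jensen's inequalities therefore give
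\begin{equation}\label{eq-transfer}
\E\la F\ra^*\leq\e^{L/4}\big(\E\la F^2\ra\big)^{1/2}.
\end{equation}

\medskip
\noindent{\bf Step 2: What the perturbation preserves.} Apply \eqref{eq-transfer} to the function $\1\{W_a\notin S\}\,\1\{G(W_a\notin S)\leq\e^{-L}\}$. By Proposition \ref{prop-few},
\begin{equation}\label{eq-S-star}
\E\big[G^*(W_a\notin S)\big]\leq\delta+\e^{L/4}\e^{-L/2}\leq2\delta .
\end{equation}
Thus the set $S$, which was chosen without looking at $\dot B'$, still carries the mass.

Next let $\varrho=\e^X/\la\e^X|W_a\ra$. The conditional Jensen inequality and the Cauchy--Schwarz inequality give $\E\la\varrho^2\ra\leq(\E\la\e^{4X}\ra\,\E\la\e^{-4X}\ra)^{1/2}\leq\e^{L/2}$. By Bayes' formula,
$$
\bar h^*(x)-\bar h(x)=\big\la\varrho\,(h-\bar h(x))\,\big|\,W_a=x\big\ra .
$$
Testing against unit vectors shows that the norm of this difference is at most $\iota(x)^{1/2}\la\varrho^2|W_a=x\ra^{1/2}$. Hence $\E\la\|\bar h^*(W_a)-\bar h(W_a)\|\ra\leq\e^{L/4}\mathscr I(a,n)^{1/2}$. The norm is also bounded by $2\sqrt{V(0)}$, so \eqref{eq-transfer} gives
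\begin{equation}\label{eq-h-star}
\E\big\la\|\bar h^*(W_a)-\bar h(W_a)\|\big\ra^*\leq C\e^{L/2}\mathscr I(a,n)^{1/4}.
\end{equation}

\medskip
\noindent{\bf Step 3: Reduction to finitely many vectors.} Let $\vartheta$ be uniform on $[0,\delta)^d$ and independent of everything else, and include its average in $\E$. Let $[x]$ be the unique point of $\vartheta+\delta\Z^d$ in $x+[0,\delta)^d$. For every $x$, the vector $[x]-x$ is uniform on $[0,\delta)^d$. Define
$$
\chi(x)=\bar h([x])\,\1\{x\in S\}.
$$
The function $\chi$ is independent of $\dot B'$. It takes at most $1+(3/\delta)^d\e^{\delta L}\leq\e^{2\delta L}$ values, each of norm at most $\sqrt{V(0)}$. Furthermore,
$$
\|\chi(x)-\bar h^*(x)\|\leq\sqrt{V(0)}\,\1\{x\notin S\}+\|\bar h([x])-\bar h^*([x])\|+\|\bar h^*([x])-\bar h^*(x)\| .
$$
Put $x=W_a$ and take $\E\la\cdot\ra^*$, integrating first over $\vartheta$. The first term is controlled by \eqref{eq-S-star}. The second is controlled by \eqref{eq-h-star} and the first part of Lemma \ref{lem-shift} for $G^*$. The third is controlled by the second part of that lemma. We obtain
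\begin{equation}\label{eq-chi}
\E\big\la\|\chi(W_a)-\bar h^*(W_a)\|\big\ra^*\leq C\delta+C\e^{L/2}\mathscr I(a,n)^{1/4}.
\end{equation}

\medskip
\noindent{\bf Step 4: Integration by parts.} Apply \eqref{eq-ibp} to $\dot B'$, conditionally on $(\mu,\dot B,\vartheta)$, and then condition on $W_a$ inside $\la\cdot\ra^*$. This gives
$$
\beta\sqrt s\ \E\big\la\big(\chi(W_a),\,\bar h^*(W_a)-\la h\ra^*\big)\big\ra^*=\E\big\la\dot B'(\chi(W_a))\big\ra^*\leq\E\Big[\max_x\dot B'(\chi(x))\Big]\leq\sqrt{4V(0)\delta L},
$$
by the usual bound for the maximum of at most $\e^{2\delta L}$ centered Gaussian variables. If $\chi(W_a)$ is replaced by $\bar h^*(W_a)$, the expectation on the left becomes
$$
\E\big\la\|\bar h^*(W_a)-\la h\ra^*\|^2\big\ra^*=\mathscr B(a,n).
$$
The error in this replacement is at most $2\sqrt{V(0)}$ times \eqref{eq-chi}. Since $L/s=2C_1$, we conclude that $\mathscr B(a,n)\leq C\sqrt\delta+C\e^{L/2}\mathscr I(a,n)^{1/4}$. \qed

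\subsection{Choice of a scale: proof of Theorem \ref{thm-decay}.}

For $0\leq u\leq t\leq T$ let
$$
\omega(t,u)=\E\big\la\,\|\la\phi_t|W_{t-u}\ra-\la\phi_t\ra\|^2\big\ra\in[0,V(0)],
$$
and put $\omega(t,u)=0$ for $u>t$. By the Markov property, conditioning $\phi_t$ on $W_{t-u}$ is the same as conditioning it on the whole path up to time $t-u$. Orthogonality of martingale increments gives
\begin{equation}\label{eq-orth}
\E\big\la\,\|\la\phi_t|W_{t-u}\ra-\la\phi_t|W_{t-w}\ra\|^2\big\ra=\omega(t,u)-\omega(t,w)\qquad(u\leq w\leq t).
\end{equation}
In particular, $\omega(t,\cdot)$ is nonincreasing.

\medskip
\noindent{\bf Step 1: Bounds in terms of $\omega$.} Directly from the definition,
\begin{equation}\label{eq-B-omega}
\mathscr B(a,n)=\frac1n\int_0^n\omega(a+w,w)\,\d w\geq\frac1n\int_0^n\omega(a+w,n)\,\d w .
\end{equation}
Let $e\in\mathfrak H$ be a unit vector, write $e_t=e(t,\cdot)$, and let $a\leq t<t'\leq a+n$. By the Markov property, the conditional covariance of $(\phi_t,e_t)$ and $(\phi_{t'},e_{t'})$ given $W_a$ is
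$$
\big\la(\phi_t,e_t)\,\big(\la\phi_{t'}|W_t\ra-\la\phi_{t'}|W_a\ra,\,e_{t'}\big)\,\big|\,W_a\big\ra\leq\sqrt{V(0)}\,\|e_t\|\,\|e_{t'}\|\,\Gamma(t,t'),
$$
where $\Gamma(t,t')^2=\big\la\|\la\phi_{t'}|W_t\ra-\la\phi_{t'}|W_a\ra\|^2\,\big|\,W_a\big\ra$. The conditional variance of $(h,e)$ is $2/n$ times the integral of these covariances over $t<t'$. By the Cauchy--Schwarz inequality, $\iota(W_a)^2\leq2V(0)n^{-2}\iint_{t<t'}\Gamma^2$. Averaging and using \eqref{eq-orth}, we get for every $n'\in[0,n]$
\begin{equation}\label{eq-I-omega}
\begin{aligned}
\mathscr I(a,n)^2&\leq\frac{2V(0)}{n^2}\int_0^n\int_0^w\big[\omega(a+w,u)-\omega(a+w,w)\big]\,\d u\,\d w\\
&\leq\frac{Cn'}n+\frac Cn\int_0^n\big[\omega(a+w,n')-\omega(a+w,n)\big]\,\d w .
\end{aligned}
\end{equation}
Now fix $J=[b,b+N]\subset[0,T]$ and put $\bar\omega(u)=\frac1N\int_J\omega(t,u)\,\d t$. The same computation without the conditioning on $W_a$ gives, for every $u\geq0$,
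\begin{equation}\label{eq-iota-omega}
\E[\iota_J^2]\leq\frac{2V(0)}{N^2}\iint_{t<t',\ t,t'\in J}\omega(t',t'-t)\,\d t\,\d t'\leq\frac{Cu}N+C\bar\omega(u).
\end{equation}

\medskip
\noindent{\bf Step 2: The pigeonhole principle.} Fix $\delta\in(0,1)$ and an integer $k\geq n_\delta$. Let $N>k^k+1$, and let $j$ be large enough for Proposition \ref{prop-perturb}. The function $\bar\omega$ is nonincreasing with values in $[0,V(0)]$. So there is $i\in\{1,\dots,k\}$ such that $n'=k^{i-1}$ and $n=k^i$ satisfy $\bar\omega(n')-\bar\omega(n)\leq V(0)/k$. Integrating \eqref{eq-B-omega} and \eqref{eq-I-omega} over $a\in J'=[b+1,b+N-n]$ gives
$$
\frac1N\int_{J'}\mathscr B(a,n)\,\d a\geq\bar\omega(n)-\frac{Cn}N,\qquad\frac1N\int_{J'}\mathscr I(a,n)^2\,\d a\leq\frac Ck .
$$
By Proposition \ref{prop-perturb} and H\"older's inequality, $\bar\omega(n)\leq C\sqrt\delta+CC_\delta k^{-1/8}+Cn/N$. Taking $u=n\leq k^k$ in \eqref{eq-iota-omega}, we arrive at
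$$
\E[\iota_J^2]\leq C\sqrt\delta+CC_\delta k^{-1/8}+Ck^k/|J| .
$$
Let $j\to\infty$, then $|J|\to\infty$, then $k\to\infty$, and finally $\delta\downarrow0$. \qed

\section{Final details.}\label{sec-final}

\subsection{Two paths meet.}

For a probability measure $\nu$ on $\R^d$, put $\Delta_r(\nu)=\nu^{\otimes2}\{(x,y)\colon|x-y|>r\}$.

\begin{prop}\label{prop-meet}
For every admissible sequence, $\displaystyle\lim_{r\to\infty}\limsup_{j\to\infty}\E\big[\Delta_r(\bQ^{\mu_j}_{T_j})\big]=0$.
\end{prop}
\begin{proof}
Fix $\delta\in(0,1)$ and take $L\geq1$ from Proposition \ref{prop-few}. For large $j$ and each $t\in[1,T_j-1]$, with probability at least $1-\delta$ the probability density $\la\phi_t\ra$ gives mass at least $1/2$ to the $\frac12$-neighborhood of the corresponding set $S$. This neighborhood has volume at most $2^d\e^{\delta L}$, so on that event $\|\la\phi_t\ra\|^2\geq4c_\delta$, where $c_\delta=2^{-d-4}\e^{-\delta L}$.

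Let $J\subset[0,T_j]$ be an interval with $|J|\geq4$. At least half of $J$ lies in $[1,T_j-1]$. By Markov's inequality, with probability at least $1-2\delta$ the lower bound holds for at least half of those times. Since $\la\cR_J\ra=|J|^{-1}\int_J\|\la\phi_t\ra\|^2\d t$,
\begin{equation}\label{eq-R-lower}
\P\big[\la\cR_J\ra<c_\delta\big]\leq2\delta .
\end{equation}
Next, $\cR_J-\la\cR_J\ra=(h_J(W)-\la h_J\ra,\,h_J(W'))+(\la h_J\ra,\,h_J(W')-\la h_J\ra)$, and the two terms are orthogonal under $G^{\otimes2}$. Hence
\begin{equation}\label{eq-R-var}
\big\la(\cR_J-\la\cR_J\ra)^2\big\ra\leq2V(0)\,\iota_J .
\end{equation}
Chebyshev's inequality now gives
\begin{equation}\label{eq-R-pos}
\E\big\la\1\{\cR_J\leq c_\delta/2\}\big\ra\leq2\delta+8V(0)c_\delta^{-2}\,\E[\iota_J].
\end{equation}

By Theorem \ref{thm-decay} we can fix $N\geq4$ such that, for $J=[T_j-N,T_j]$ and all large $j$, the right side is at most $3\delta$. If $\cR_J>0$, the two paths are within distance $1$ of each other at some time in $J$. When the noise in $J$ is erased, the increments of the path in $J$ become Brownian. So Lemma \ref{lem-erase} yields
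$$
\E\big[\Delta_r(\bQ^{\mu_j}_{T_j})\big]\leq3\delta+2\e^{\kappa N}\,\bP_0\Big[\sup_{t\leq N}|W_N-W_t|>\frac{r-1}2\Big].
$$
Let $j\to\infty$, then $r\to\infty$, and then $\delta\downarrow0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-main} and Corollary \ref{cor-APA}.}

\mbox{}

\noindent{\bf Step 1: Fixed times.} We claim that
\begin{equation}\label{eq-Delta-1}
\lim_{r\to\infty}\ \sup_{T>0}\ \E[\Delta_r(\bQ_T)]=0 .
\end{equation}
Otherwise there are $\eps>0$ and times $T_j$ with $\E[\Delta_j(\bQ_{T_j})]>\eps$ for all $j$. By Lemma \ref{lem-erase}, $\E[\Delta_j(\bQ_T)]\leq2\e^{\kappa T}\bP_0[|W_T|>j/2]$, which forces $T_j\to\infty$. By Lemma \ref{lem-adm}, the sequence $(\delta_0,T_j)$ is admissible. Since $\Delta_r$ is nonincreasing in $r$, this contradicts Proposition \ref{prop-meet}.

\medskip
\noindent{\bf Step 2: Time averages.} Fix $\eps>0$. There is $k\in\N$ such that, for every random initial distribution $\mu$,
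\begin{equation}\label{eq-finite}
\max_{1\leq\ell\leq k}\big[f_\mu(k+\ell)-f_\mu(k)\big]\leq\frac1k\quad\Longrightarrow\quad\E[\Delta_k(\bQ_k^\mu)]\leq\eps .
\end{equation}
Indeed, if there were a counterexample $\mu_k$ for each $k$, then $(\mu_k,k)$ would be an admissible sequence violating Proposition \ref{prop-meet}.

For deterministic $\nu$, write $F_u(\nu)=f_\nu(u)$ and $H(\nu)=\E[\Delta_k(\bQ_k^\nu)]$. By the Markov property,
$$
\E[\log Z_{t+u}-\log Z_t\,|\,\mathcal F_t]=F_u(\bQ_t),\qquad\E[\Delta_k(\bQ_{t+k})\,|\,\mathcal F_t]=H(\bQ_t).
$$
By \eqref{eq-conc} we have $\Var(\log Z_u^\nu)\leq\kappa u$ for all $\nu$, and $\E|\log Z_t-f(t)|^4\leq Ct^2$. Hence, for fixed $u$,
$$
\sum_{n\geq1}\E\Big[\Big(\frac1n\int_n^{n+u+1}|\log Z_t-f(t)|\,\d t\Big)^4\Big]<\infty .
$$
Since $f(t)=o(t)$, it follows that $\frac1T\int_T^{T+u}\log Z_t\,\d t\to0$ a.s., and therefore $\frac1T\int_0^T(\log Z_{t+u}-\log Z_t)\,\d t\to0$ a.s. By Lemma \ref{lem-lln}, almost surely,
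$$
\frac1T\int_0^TF_u(\bQ_t)\,\d t\to0\quad\text{for all }u\in\N,\qquad\frac1T\int_0^T\big[\Delta_k(\bQ_{t+k})-H(\bQ_t)\big]\,\d t\to0 .
$$
Fix a realization for which these limits hold. Let $\mu$ be $\bQ_t$ at a uniformly chosen time $t\in[0,T]$, and use it as the initial distribution for a new independent noise. Then $f_\mu(u)=\frac1T\int_0^TF_u(\bQ_t)\,\d t$, so the hypothesis of \eqref{eq-finite} holds for large $T$. Its conclusion reads $\frac1T\int_0^TH(\bQ_t)\,\d t\leq\eps$. Thus
\begin{equation}\label{eq-Delta-2}
\limsup_{T\to\infty}\frac1T\int_0^T\Delta_k(\bQ_t)\,\d t\leq\eps\qquad\P\text{-a.s.},
\end{equation}
with a deterministic $k=k(\eps)$.

\medskip
\noindent{\bf Step 3: Centering at the mode.} For $r,r_0\geq1$ we claim that
\begin{equation}\label{eq-mode}
\bQ_t\big[B_{r+2}(x_t)^{\rm c}\big]\leq2\Delta_{r_0}(\bQ_t)+Cr_0^d\,\Delta_r(\bQ_t).
\end{equation}
This is trivial if $\Delta_{r_0}(\bQ_t)\geq1/2$. Otherwise some closed ball of radius $r_0$ has mass at least $1/2$, so $\bQ_t[B_1(x_t)]\geq1/(Cr_0^d)$. Then \eqref{eq-mode} follows from $\bQ_t[B_1(x_t)]\,\bQ_t[B_{r+2}(x_t)^{\rm c}]\leq\Delta_r(\bQ_t)$. Using \eqref{eq-Delta-1} and \eqref{eq-Delta-2}, choose first $r_0$ and then $r$. This proves Theorem \ref{thm-main}.

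For Corollary \ref{cor-APA}, cover $B_r(x_t)$, where $r\geq1$, by at most $Cr^d$ sets of diameter less than $1$. Each such set that meets $U_{t,\eps_t}^{\rm c}$ has mass at most $\eps_t|B_1(0)|$. So whenever $r_t\geq r$,
$$
\bQ_t\big[U_{t,\eps_t}\cap B_{r_t}(x_t)\big]\geq\bQ_t[B_r(x_t)]-Cr^d\eps_t .
$$
Both assertions now follow from Theorem \ref{thm-main}. \qed

\subsection{Proof of Theorem \ref{thm-second}.}

Let $T=T_j\to\infty$, $\mu_j=\delta_0$ and $J=[0,T]$. By Lemma \ref{lem-adm} and Theorem \ref{thm-decay}, $\E[\iota_J]\to0$. So \eqref{eq-overlap} follows from \eqref{eq-R-var} and \eqref{eq-R-pos}.

Let $F=\log\mathscr Z_T$. Its first two Malliavin derivatives are $DF=\beta\sqrt T\la h_J\ra$ and $D^2F=\beta^2T\,\mathrm{Cov}_G(h_J)$. Thus $\|DF\|^2=\beta^2T\la\cR_J\ra\leq\kappa T$. The covariance operator has trace at most $V(0)$ and operator norm $\iota_J$, so $\|D^2F\|^2_{\rm HS}\leq\beta^4T^2V(0)\iota_J$. Let $D^*$ be the adjoint of $D$. Its standard second moment formula (\cite[Proposition 1.3.1]{N06}) gives
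$$
\E\big[(D^*DF)^2\big]=\E\|DF\|^2+\E\|D^2F\|_{\rm HS}^2=o(T^2).
$$
Given $x$ and $r$, choose a nondecreasing $C^1$ function $\psi$ with bounded derivative, such that $\psi'=1$ on $[x-r,x+r]$ and $|\psi|\leq r+1$. Then
$$
\beta^2Tc_\delta\,\P\big[|F-x|\leq r,\ \la\cR_J\ra\geq c_\delta\big]\leq\E\big[\psi'(F)\|DF\|^2\big]=\E\big[\psi(F)\,D^*DF\big]\leq(r+1)\,o(T),
$$
uniformly in $x$. By \eqref{eq-R-lower}, $\limsup_j\sup_x\P[|F-x|\leq r]\leq2\delta$. Since $\delta$ and the sequence $(T_j)$ are arbitrary, \eqref{eq-fluct} follows. \qed

\appendix
\section{}\label{sec-appendix}

We prove the two auxiliary estimates used above.

\begin{lemma}\label{lem-kernel}
$\E[\bar\eta_0(0,z)]\leq C\e^{-|z|^2/4}$ for all $z\in\Z^d$, and $\E|\log\eta|<\infty$.
\end{lemma}
\begin{proof}
Let $b$ be a Brownian bridge from $0$ to $0$ on $[0,1]$, with expectation $\bE^{\rm br}$. Let $\Xi_b(x,y)$ be the value of $\sH_{[0,1]}$ on the path $t\mapsto b_t+(1-t)x+ty$. Then
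$$
Z_{0,1}(x,y)=\e^{-p}g_1(y-x)\,\bE^{\rm br}\big[\e^{\beta\Xi_b(x,y)}\big].
$$
Since $\phi\in C_c^\infty$, the centered Gaussian field $\Xi_b$ has a smooth version. Its derivatives of order at most $2d$ have variances bounded uniformly in $b,x,y$. The second moments of the corresponding derivatives of $\e^{\beta\Xi_b}$ are therefore bounded as well. The Sobolev inequality on the unit cube $\cell_0\times\cell_z$ gives
$$
\E\sup_{\cell_0\times\cell_z}\big(|\Xi_b|+\e^{\beta\Xi_b}\big)\leq C,
$$
uniformly in $b$ and $z$. The first claim follows because $g_1(y-x)\leq C\e^{-|z|^2/4}$ on this cube. For the second, note that $\log\eta\leq\bar\eta_0(0,0)$, while Jensen's inequality gives $\log\eta\geq-C-\beta\,\bE^{\rm br}\sup_{\cell_0\times\cell_0}|\Xi_b|$.
\end{proof}

\begin{lemma}\label{lem-lln}
Let $u>0$, and let $(\xi_t)_{t\geq0}$ be a measurable process such that $\xi_t$ is $\mathcal F_{t+u}$-measurable, $\E[\xi_t|\mathcal F_t]=0$ and $\sup_t\E[\xi_t^2]<\infty$. Then $\frac1T\int_0^T\xi_t\,\d t\to0$ almost surely.
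\end{lemma}
\begin{proof}
The variables $\xi_t$ and $\xi_{t'}$ are orthogonal when $|t-t'|\geq u$, so $\E[(\int_0^T\xi_t\,\d t)^2]=O(T)$. Hence both $n^{-2}\int_0^{n^2}\xi_t\,\d t$ and $n^{-2}\int_{n^2}^{(n+1)^2}|\xi_t|\,\d t$ have second moments $O(n^{-2})$. These are summable, so both sequences tend to zero almost surely.
\end{proof}

\end{document}
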